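\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\spn}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[The first $L^2$-Betti number in all characteristics]{The first $L^2$-Betti number of a locally indicable group is independent of the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $G$ is a countable locally indicable group, $k$ is any field, and $\D$ is a Hughes-free division ring for $kG$, then the dimension of $H_1(G;\D)$ is the first $L^2$-Betti number of $G$. In every higher degree such dimensions are known to depend on $k$. We also prove that $L^2$-independence and the $L^2$-closure of a subgroup do not depend on $k$. As an application, for finite $2$-complexes and compact orientable manifolds of dimension at most four with fundamental group $G$, all Betti numbers over $\D$ agree with the $L^2$-Betti numbers.
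\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Although $L^2$-Betti numbers are defined by analytic means, for many torsion-free groups they are dimensions of vector spaces over a division ring containing the group algebra. This description has been behind much of their recent use in group theory. It also makes sense over fields of positive characteristic, where there is no von Neumann algebra, and one would like to know when the resulting invariants are new.

The natural setting is that of locally indicable groups, those whose nontrivial finitely generated subgroups all map onto $\Z$. For such a group $G$ and a field $k$, Hughes \cite{Hughes} singled out a class of division rings of fractions of $kG$, now called Hughes-free, and showed that there is at most one. We denote it by $\D_{kG}$ and set
$$
b_n^{(2)}(G;k)=\dim_{\D_{kG}}H_n(G;\D_{kG}).
$$
Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL} proved that $\D_{kG}$ always exists in characteristic zero, and $b_n^{(2)}(G;\Q)$ is the usual $L^2$-Betti number $b_n^{(2)}(G)$. Existence in positive characteristic is conjectured in \cite{J:univ}. It is known for bi-orderable groups, for residually (amenable and locally indicable) groups \cite{J:univ}, and for locally indicable virtually compact special groups \cite{FS}; see \cite{FGS} for further classes. The numbers $b_n^{(2)}(G;k)$ are studied, for example, in \cite{AL, Fisher, FHL, FK}.

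For each $n\geq 2$ they depend on $k$. If $A_L$ is the right-angled Artin group on a finite flag complex $L$, then $b_n^{(2)}(A_L;k)=\dim_k\tilde H_{n-1}(L;k)$. This was found by Avramidi--Okun--Schreve \cite{AOS} in terms of homology growth; for the version with division rings see Fisher--Hughes--Leary \cite{FHL}. What remains is the question whether the \emph{first} Betti number can depend on $k$. It is the counterpart, for division rings, of the question of Ershov--L\"uck \cite[Question 1.5]{EL} comparing the growth of first homology over $\Q$ and over $\F_p$.

The closest earlier results that we know of concern special classes of groups. For infinite finitely generated RFRS groups, the theorems of Kielak \cite{Kielak} and Fisher \cite{Fisher} show that $b_1^{(2)}(G;k)$ vanishes exactly when $G$ virtually algebraically fibers, so that its vanishing does not depend on $k$. For subgroups there is the subgroup rigidity theorem of Jaikin-Zapirain \cite{J:rigid} in free groups, and recent work over arbitrary fields in surface and limit groups \cite{SR}.

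In Theorem \ref{thm:b1} we answer the question in every case in which the invariant is defined. If $G$ is a countable locally indicable group and $\D_{kG}$ exists, then
$$
b_1^{(2)}(G;k)=b_1^{(2)}(G).
$$
No finiteness or residual property of $G$ is assumed. The equality comes from a finer statement. Write $I_G\subseteq \Z G$ for the augmentation ideal. Theorem \ref{thm:matroid} says that for $g\in G$ and $T\subseteq G$, the truth of
$$
1\otimes (g-1)\ \in\ \sum_{s\in T}\D_{kG}\otimes (s-1)\qquad\text{in }\D_{kG}\otimes_{\Z G}I_G
$$
is independent of $k$. It follows that $L^2$-independence and $L^2$-closures of arbitrary subgroups are the same in all characteristics (Corollary \ref{cor:subgroups}).

Degree one is special because linear dependence among the edges of a graph, modulo cycles, is a matter of connectivity and so does not see the field. The same fact underlies the invariant of Bieri--Neumann--Strebel \cite{BNS} and its use in \cite{Kielak}. The difficulty is to carry it over to coefficients built by nested inversions, when no map between the two division rings is available. We do this one linear relation at a time. The coefficients of a relation over the first division ring are expanded in Laurent series and truncated, which gives a simpler relation in a graph where the high edges have been contracted. By transfinite induction that relation has a counterpart over the second division ring, and a valuation argument then removes the high edges. The induction on coefficients is a form of the one due to Hughes \cite{Hughes} and Dicks--Herbera--S\'anchez \cite{DHS}, also used in \cite{JL}. We combine it with the induction on supports of Higman \cite{Higman} and Howie--Schneebeli \cite{HS}.

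Some applications are given in Section \ref{sec:app}. If $X$ is a finite $2$-complex, or a compact orientable manifold of dimension at most four, whose fundamental group is as above, then
$$
b_n^{(2)}(X;k)=b_n^{(2)}(X)\qquad\text{for all } n.
$$
In particular, for these $4$-manifolds the Singer conjecture is equivalent to its analogue in characteristic $p$. In high dimensions the mod $p$ analogue, phrased in terms of homology growth, is false \cite{AOS}.

We should say what is not proved here. We do not construct $\D_{kG}$ in any new case, and we make no claim about the growth of mod $p$ homology along a given chain of finite index subgroups.

The paper is organized as follows. Section \ref{sec:prelim} collects facts about Hughes-free division rings and regular lattices. The induction is carried out in Section \ref{sec:induction}. In Section \ref{sec:b1} we apply it to the augmentation ideal, and in Section \ref{sec:app} we treat complexes and manifolds and show that the hypotheses are needed.

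\textbf{Notation:} Throughout, $G$ is a locally indicable group and $k,k'$ are fields. Groups act on the left and vector spaces are left vector spaces. For a set $E$, we write $\Z[E]$ for the free abelian group on $E$. The letter $\omega$ denotes the first infinite ordinal.

\section{Preliminaries}\label{sec:prelim}
This section fixes our conventions for division rings and introduces the lattices to which the main argument applies.

\subsection{Hughes-free division rings}
Let $\D$ be a division ring which contains $kG$ and is generated by it. For a subgroup $K\leq G$, write $\D_K$ for the division subring generated by $kK$. In particular $\D_1=k$.

\begin{definition}
We say that $\D$ is \textit{Hughes-free} if the following holds. For every finitely generated $H\leq G$, every epimorphism $\phi:H\to\Z$ with kernel $N$, and every $t\in H$ with $\phi(t)=1$, the powers $t^i$, $i\in\Z$, are linearly independent over $\D_N$.
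\end{definition}

If $\D$ is Hughes-free for $kG$, then $\D_K$ is Hughes-free for $kK$. We use the following results only to interpret and apply our theorem.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{(\cite{Hughes})} Any two Hughes-free division rings for $kG$ are isomorphic by an isomorphism which is the identity on $kG$.
\item \textup{(\cite{JL})} If $G$ is countable, the division closure of $\Q G$ in the algebra of operators affiliated to the group von Neumann algebra is a Hughes-free division ring $\D_{\Q G}$. Consequently \textup{(see \cite[Chapter 10]{Luck})} the $L^2$-Betti numbers of a free $G$-CW complex $Y$ are the dimensions of the homology groups of $\D_{\Q G}\otimes_{\Z G}C_*(Y)$.
\end{enumerate}
\end{theorem}

Let $\D$ be Hughes-free and let $H,\phi,N,t$ be as in the definition. Conjugation by $t$ preserves $\D_N$, so $\bigoplus_i\D_Nt^i$ is a skew Laurent polynomial ring. It is an Ore domain lying between $kH$ and $\D_H$, so $\D_H$ is its division ring of fractions. We therefore have an embedding in the division ring of skew Laurent series,
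\begin{equation}\label{eqn:series}
\D_H\hookrightarrow \D_N((t)),\qquad a\mapsto \sum_{i\geq i_0}a_i,\quad a_i\in\D_Nt^i .
\end{equation}
Elements of $\D_Nt^i$ are called \textit{homogeneous of degree $i$}, and the $a_i$ are the \textit{terms} of $a$. Let $\nu(a)$ be the least degree of a nonzero term, with $\nu(0)=\infty$. Then $\nu$ is a valuation on $\D_H$ which is zero on $\D_N\setminus\{0\}$ and restricts to $\phi$ on $H$.

\subsection{Permutation modules}\label{sub:perm}
Let $K\leq G$ and let $E$ be a free $K$-set. Write
$$
\D_K\spn{E}=\D_K\otimes_{\Z K}\Z[E].
$$
Any set of orbit representatives is a basis of this vector space. We use the same letter for an element of $\Z[E]$ and for its image in $\D_K\spn{E}$. If $H\leq K$ and $E'\subseteq E$ is $H$-invariant, there is a natural $\D_H$-linear map $\D_H\spn{E'}\to\D_K\spn{E}$.

\begin{lemma}\label{lem:inj}
Suppose that $\D$ is Hughes-free.
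\begin{enumerate}
\item If $H\backslash E'\to K\backslash E$ is injective, then so is $\D_H\spn{E'}\to\D_K\spn{E}$.
\item If $H$ is finitely generated and $N$ is the kernel of an epimorphism $\phi:H\to\Z$, then $\D_N\spn{E}\to\D_H\spn{E}$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), a set of representatives for $H\backslash E'$ extends to one for $K\backslash E$. For (2), let $B$ be a set of representatives for $H\backslash E$. The elements $t^i\beta$, with $i\in\Z$ and $\beta\in B$, form a basis of $\D_N\spn{E}$. Their images are independent over $\D_N$ because $\D$ is Hughes-free.
\end{proof}

In the situation of (2), having chosen $B$, we extend $\nu$ to $\D_H\spn{E}$ by
$$
\nu\Big(\sum_{\beta\in B} x_\beta\beta\Big)=\min_\beta\nu(x_\beta).
$$
Then $\nu(ax)=\nu(a)+\nu(x)$ and $\nu(x+y)\geq\min(\nu(x),\nu(y))$. Also $\nu(g\beta)=\phi(g)$ for $g\in H$. An element $x$ of $\D_N\spn{E}$ has $\nu(x)>L$ exactly when it involves only basis elements $t^i\beta$ with $i>L$.

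\subsection{Regular lattices}
The following is a version of Tutte's notion of a regular chain group \cite{Tutte}. It does not involve a group action.

\begin{definition}
A subgroup $W\subseteq\Z[E]$ is \textit{regular} if the following holds for every $F\subseteq E$, every $e\in E$, and every field $k$: if $e$ lies in the $k$-span of the image of $W\cup F$ in $k[E]$, then $e\in W+\Z[F]$.
\end{definition}

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item If $W$ is regular, then so is $W+\Z[F]$ for every $F\subseteq E$.
\item If $E$ is the set of edges of an oriented graph with vertex set $V$, then the kernel of the boundary map $\partial:\Z[E]\to\Z[V]$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement is immediate from the definition. For the second, suppose that $e$ lies in the $k$-span of $\ker\partial\cup F$. Let $C\subseteq V$ be the set of vertices joined to the initial vertex of $e$ by an unoriented path with edges in $F$. Composing $\partial$ with the indicator function of $C$ gives a linear form $k[E]\to k$. It vanishes on $\ker\partial$ and on $F$, hence on $e$. So the terminal vertex of $e$ lies in $C$. A path to it gives $z\in\Z[F]$ with $\partial z=\partial e$, and $e=(e-z)+z$.
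\end{proof}

\section{Hughes' induction for linear relations}\label{sec:induction}
Here we prove that linear relations modulo a regular lattice pass from one Hughes-free division ring to any other. We first need a measure of complexity for elements of a division ring which drops under series expansion. Dicks--Herbera--S\'anchez \cite{DHS} construct one using rooted trees. We give a self-contained variant using ordinals, in the form that our argument requires. In this section $\D$ is a Hughes-free division ring for $kG$.

\subsection{Expressions and their weights}
Write $\oplus$ and $\odot$ for the natural (Hessenberg) sum and product of ordinals. They satisfy the laws of a commutative semiring. The sum is strictly increasing in each variable, and so is the product when the other variable is nonzero. The ordinals below $\omega^\alpha$ are closed under $\oplus$, and those below $\omega^{\omega^\alpha}$ are closed under both operations. These facts are read off from Cantor normal forms.

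\begin{definition}
An \textit{expression} $f$ is a formal object with a \textit{value} $[f]\in\D$, a finite set of \textit{labels} in $G$, and an ordinal \textit{weight} $w(f)\geq1$. Expressions are generated by the following rules.
\begin{enumerate}
\item Each $\lambda\in k$ is an expression, with value $\lambda$ and weight $1$.
\item If $f,f'$ are expressions and $g\in G$, then $f+f'g$ is an expression, with value $[f]+[f']g$ and weight $w(f)\oplus w(f')$.
\item If $f,f'$ are expressions, then $ff'$ is an expression, with value $[f][f']$ and weight $w(f)\odot w(f')$.
\item If $f$ is an expression and $[f]\neq0$, then $f^{-1}$ is an expression, with value $[f]^{-1}$ and weight $\omega^{\omega^{w(f)}}$.
\end{enumerate}
The labels of an expression are the elements $g$ used in the applications of (2) in its construction. An expression is \textit{over} a subgroup $K$ if all of its labels lie in $K$.
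\end{definition}

Let ${}^gf$ be obtained from $f$ by conjugating every label by $g$. It has the same weight as $f$ and its value is $g[f]g^{-1}$. We have the identities
\begin{equation}\label{eqn:rules}
\begin{aligned}
{}[f]g+[f']g'&=[f+f'(g'g^{-1})]\,g,\\
[f]g\cdot[f']g'&=[f\cdot{}^gf']\,gg',\\
([f]g)^{-1}&=[({}^{g^{-1}}f)^{-1}]\,g^{-1}\qquad\text{if }[f]\neq 0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:expr}
For $K\leq G$, the elements of $\D_K$ are exactly the products $[f]g$ with $f$ an expression over $K$ and $g\in K$.
\end{lemma}
\begin{proof}
These products lie in $\D_K$. By (\ref{eqn:rules}) they form a division subring containing $k$ and $K$.
\end{proof}

\begin{proposition}[cf.~\cite{DHS}]\label{prop:drop}
Let $H\leq G$ be finitely generated and let $N$ be the kernel of an epimorphism $\phi:H\to\Z$. Let $f$ be an expression over $H$ which is not over $N$. Then every nonzero term of $[f]$ in the expansion \textup{(\ref{eqn:series})} has the form $[f']g$, where $g\in H$, the expression $f'$ is over $N$, and $w(f')<w(f)$.
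\end{proposition}
\begin{proof}
By Lemma \ref{lem:expr}, a nonzero homogeneous element $a$ can be written as $[f']g$ with $f'$ over $N$ and $g\in H$. Necessarily $\phi(g)$ is the degree of $a$. Let $c(a)$ be the least weight of such an $f'$, and put $c(0)=0$. Since $N$ is normal in $H$, the identities (\ref{eqn:rules}) show that for homogeneous $a,b$ and $g\in H$,
\begin{equation}\label{eqn:c}
\begin{gathered}
c(\pm ag)=c(a),\qquad c(ab)\leq c(a)\odot c(b),\qquad c(a^{-1})\leq\omega^{\omega^{c(a)}}\ \text{ if }a\neq0,\\
c(a+b)\leq c(a)\oplus c(b)\quad\text{if $a$ and $b$ have the same degree.}
\end{gathered}
\end{equation}
We prove the following two statements for every expression $f$ over $H$, with terms $a_i$, by induction on the construction of $f$.
\begin{itemize}
\item[(a)] $\bigoplus_{i\in I}c(a_i)\leq w(f)$ for every finite $I\subseteq\Z$.
\item[(b)] If $f$ is not over $N$, then $c(a_i)<w(f)$ for all $i$.
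\end{itemize}
If $f$ is over $N$, then $[f]=a_0$ and both are clear. So suppose that $f$ is not over $N$. We write $a_i'$ and $a_i''$ for the terms of $[f']$ and $[f'']$.

Suppose that $f=f'+f''g$. Then $a_i=a_i'+a''_{i-\phi(g)}g$, and (a) follows from (\ref{eqn:c}) and the inductive hypothesis. If one of $f',f''$ is not over $N$, then (b) for that one and (a) for the other give (b) for $f$. If both are over $N$, then $\phi(g)\neq0$. Each $a_i$ is then $0$, $[f']$, or $[f'']g$, and so $c(a_i)\leq\max(w(f'),w(f''))<w(f)$.

Suppose that $f=f'f''$. Each $a_i=\sum_ja_j'a''_{i-j}$ is a finite sum. Given $I$, choose a nonempty finite set $J$ containing all indices of the factors of the nonzero products occurring for $i\in I$. Then
$$
\bigoplus_{i\in I}c(a_i)\leq\Big(\bigoplus_{j\in J}c(a_j')\Big)\odot\Big(\bigoplus_{j\in J}c(a_j'')\Big)\leq w(f).
$$
If $f'$ is not over $N$, then $\gamma=\max_{j\in J}c(a_j')$ is less than $w(f')$. Each $a''_j$ occurs at most once in the sum for $a_i$, so for $i\in I$,
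$$
c(a_i)\leq\gamma\odot\bigoplus_{j\in J}c(a_j'')\leq\gamma\odot w(f'')<w(f).
$$
The case in which $f''$ is not over $N$ is symmetric.

Finally, suppose that $f=(f')^{-1}$ and put $\alpha=w(f')$. Since $f'$ is not over $N$, we have $c(a_j')<\alpha\leq\omega^{\omega^\alpha}$ for all $j$. If $a_m'$ is the lowest nonzero term, then also $c((a_m')^{-1})<\omega^{\omega^\alpha}$ by (\ref{eqn:c}). The expansion of $[f]$ is
$$
\sum_{r\geq0}\Big(-(a_m')^{-1}\sum_{j>m}a_j'\Big)^r(a_m')^{-1}.
$$
Thus $a_i$ is a finite signed sum of products, each of degree $i$, of the elements $(a_m')^{-1}$ and $a_j'$. The ordinals below $w(f)=\omega^{\omega^\alpha}$ are closed under $\oplus$ and $\odot$, so (a) and (b) follow from (\ref{eqn:c}).
\end{proof}

\subsection{Transfer of relations}
We now bring in a second field $k'$ and a Hughes-free division ring $\D'$ for $k'G$. Expressions always take their values in $\D$.

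\begin{theorem}\label{thm:transfer}
Let $K\leq G$, let $E$ be a free $K$-set, and let $W\subseteq\Z[E]$ be a regular $K$-invariant subgroup. An element $e\in E$ lies in the span of $W$ in $\D_K\spn{E}$ if and only if it lies in the span of $W$ in $\D'_K\spn{E}$.
\end{theorem}
\begin{proof}
By symmetry it suffices to prove one implication. A \textit{certificate} for $(K,E,W,e)$ is a finite list of pairs $(f_j,r_j)$, with $f_j$ an expression over $K$ and $r_j\in W$, such that
\begin{equation}\label{eqn:cert}
e=\sum_j[f_j]\,r_j\qquad\text{in }\D_K\spn{E}.
\end{equation}
If $e$ lies in the span of $W$ in $\D_K\spn{E}$, then a certificate exists, by Lemma \ref{lem:expr} and the invariance of $W$.

Given a certificate, let $\Sigma\subseteq E$ be the finite set consisting of $e$ and the supports of the $r_j\in\Z[E]$. Put
$$
\alpha=\bigoplus_j\omega^{w(f_j)},\qquad P=\{g\in K\mid g\Sigma\cap\Sigma\neq\emptyset\}.
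$$
The set $P$ is finite because the action is free. We show that the existence of a certificate implies that $e$ lies in the span of $W$ in $\D'_K\spn{E}$. The proof is by induction on the pair $(\alpha,|P|)$ in the lexicographic order, for all quadruples $(K,E,W,e)$ at once.

\textit{Step 1: reduction to a finitely generated group.}
Let $H\leq K$ be generated by $P$ and the labels of the $f_j$, and put $E'=H\Sigma$. Two elements of $\Sigma$ in the same $K$-orbit differ by an element of $P$, so $H\backslash E'\to K\backslash E$ is injective. By Lemma \ref{lem:inj}(1), the equation (\ref{eqn:cert}) holds in $\D_H\spn{E'}$, and hence in $\D_H\spn{E}$. The same list is therefore a certificate for $(H,E,W,e)$, with the same $\alpha$ and $P$. The conclusion for $H$ implies the conclusion for $K$, so we may assume that $K=H$.

If $H$ is trivial, then (\ref{eqn:cert}) says that $e$ lies in the $k$-span of $W$. By regularity $e\in W$, and we are done. Otherwise local indicability provides an epimorphism $\phi:H\to\Z$. Let $N$ be its kernel. By Lemma \ref{lem:inj}(2) we may view $\D_N\spn{E}$ as a subset of $\D_H\spn{E}$.

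\textit{Step 2: the case in which every $f_j$ is over $N$.}
Both sides of (\ref{eqn:cert}) then lie in $\D_N\spn{E}$, so our list is a certificate for $(N,E,W,e)$. The ordinal $\alpha$ is unchanged and $P$ is replaced by $P\cap N$. Since $P$ and the labels generate $H$, and the labels lie in $N$, we have $P\cap N\neq P$. By induction $e$ lies in the span of $W$ in $\D'_N\spn{E}$, and hence in $\D'_H\spn{E}$.

\textit{Step 3: truncation.}
From now on suppose that some $f_j$ is not over $N$. Choose representatives $B$ for $H\backslash E$ and define $\nu$ on $\D_H\spn{E}$ as in Section \ref{sub:perm}. For an integer $L\geq\nu(e)$ set
$$
F_L=\{\sigma\in E'\mid\nu(\sigma)>L\},\qquad W_L=W+\Z[F_L].
$$
Both are $N$-invariant, and $W_L$ is regular by Lemma \ref{lem:regular}(1). We claim that $(N,E,W_L,e)$ has a certificate whose ordinal is less than $\alpha$.

Write the nonzero terms of $[f_j]$ as $a_{ji}=[f_{ji}]g_{ji}$, where $a_{ji}$ has degree $i$, $g_{ji}\in H$, and $f_{ji}$ is over $N$. If $f_j$ is over $N$, there is at most one such term and we take $f_{j0}=f_j$ and $g_{j0}=1$. If $f_j$ is not over $N$, we use Proposition \ref{prop:drop} to arrange that $w(f_{ji})<w(f_j)$. Choose $M\geq0$ with $M+\nu(\sigma)\geq L$ for all $\sigma\in\Sigma$, and consider the element
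$$
x=e-\sum_j\sum_{i\leq M}[f_{ji}]\,(g_{ji}r_j)\ \in\ \D_N\spn{E'}.
$$
The sums here are finite. By (\ref{eqn:cert}), in $\D_H\spn{E}$ we have
$$
x=\sum_j\Big([f_j]-\sum_{i\leq M}a_{ji}\Big)r_j .
$$
Each coefficient on the right has valuation greater than $M$, so $\nu(x)>L$. Therefore $x$ lies in the $\D_N$-span of $F_L$.

Let $\pi:\Z[E]\to\Z[E]$ be the projection which kills $F_L$ and fixes the other elements of $E$. It is $N$-equivariant, so it induces a linear endomorphism of $\D_N\spn{E}$. This kills $x$ and fixes $e$, whence
$$
e=\sum_j\sum_{i\leq M}[f_{ji}]\,\pi(g_{ji}r_j)\qquad\text{in }\D_N\spn{E}.
$$
As $g_{ji}r_j\in W$ and $\pi(W)\subseteq W_L$, this is a certificate for $(N,E,W_L,e)$. The contribution to the ordinal of an $f_j$ which is over $N$ has not increased. For every other $j$, and there is at least one, the summand $\omega^{w(f_j)}$ has been replaced by a finite natural sum of smaller powers of $\omega$. This proves the claim.

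By induction we conclude that
\begin{equation}\label{eqn:approx}
e\text{ lies in the span of }W\cup F_L\text{ in }\D'_N\spn{E},\quad\text{for every }L\geq\nu(e).
\end{equation}

\textit{Step 4: removing the error.}
Suppose that $e$ is not in the span of $W$ in $\D'_H\spn{E}$. Then there is a $\D'_H$-linear form $\ell:\D'_H\spn{E}\to\D'_H$ which vanishes on $W$ and has $\ell(e)=1$. Since $\D'$ is Hughes-free, $\phi$ defines a valuation $\nu'$ on $\D'_H$. The set $B\cap E'$ is finite, so there is an integer $C$ with $\nu'(\ell(\beta))\geq-C$ for all $\beta\in B\cap E'$. For $\sigma=g\beta\in E'$ we obtain
$$
\nu'(\ell(\sigma))=\phi(g)+\nu'(\ell(\beta))\geq\nu(\sigma)-C.
$$
Take $L\geq\max(C,\nu(e))$. Then $\nu'(\ell(\sigma))>0$ for all $\sigma\in F_L$. By (\ref{eqn:approx}), $1=\ell(e)$ is a finite $\D'_N$-linear combination of these elements $\ell(\sigma)$. This gives $\nu'(1)>0$, a contradiction.
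\end{proof}

\section{The first Betti number}\label{sec:b1}
We now apply Theorem \ref{thm:transfer} to the complete graph on $G$. As before, $\D$ and $\D'$ are Hughes-free division rings for $kG$ and $k'G$. For $g\in G$, write $dg$ for the element $1\otimes(g-1)$ of $\D\otimes_{\Z G}I_G$ or of $\D'\otimes_{\Z G}I_G$. These elements span.

\begin{theorem}\label{thm:matroid}
Let $T\subseteq G$ and $g\in G$. Then $dg$ lies in the span of $\{ds\mid s\in T\}$ over $\D$ if and only if it does so over $\D'$. In particular, the family $(ds)_{s\in T}$ is linearly independent (resp.~a basis) over $\D$ if and only if it is so over $\D'$.
\end{theorem}
\begin{proof}
Consider the graph with vertex set $G$ and edge set $E=G\times G$, where $(x,y)$ runs from $x$ to $y$. The diagonal action of $G$ on $E$ is free, and $\partial$ induces an isomorphism $\Z[E]/\ker\partial\cong I_G$. Put
$$
F=\{(x,xs)\mid x\in G,\ s\in T\},\qquad W=\ker\partial+\Z[F].
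$$
Then $W$ is invariant, and it is regular by Lemma \ref{lem:regular}. By right exactness of the tensor product, the quotient of $\D\spn{E}$ by the span of $W$ is the quotient of $\D\otimes_{\Z G}I_G$ by the span of the $ds$, $s\in T$. The edge $(1,g)$ corresponds to $dg$. The same holds for $\D'$, so the first statement follows from Theorem \ref{thm:transfer}. The second follows because a family is independent exactly when no member lies in the span of the others.
\end{proof}

\begin{theorem}\label{thm:b1}
Let $G$ be a locally indicable group and let $\D$, $\D'$ be Hughes-free division rings for $kG$, $k'G$. Then
$$
\dim_{\D}H_1(G;\D)=\dim_{\D'}H_1(G;\D').
$$
If $G$ is countable, the common value is $b_1^{(2)}(G)$.
\end{theorem}
\begin{proof}
We may assume that $G$ is nontrivial. The augmentation sequence then gives an exact sequence
$$
0\to H_1(G;\D)\to\D\otimes_{\Z G}I_G\to\D\to0,
$$
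where the last map is onto because $g-1$ is invertible in $\D$ for $g\neq1$. There is a similar sequence for $\D'$. Choose $T\subseteq G$ such that $(ds)_{s\in T}$ is a basis of the middle term. By Theorem \ref{thm:matroid} it is also a basis over $\D'$, which proves the equality. For the last statement take $\D'=\D_{\Q G}$ and use Theorem \ref{thm:known}(2).
\end{proof}

Since $G$ need not be finitely generated, the theorem applies to all subgroups of $G$ as well, for instance to kernels of homomorphisms $G\to\Z$.

A subgroup $H\leq G$ is called \textit{$\D$-independent} if the natural map
\begin{equation}\label{eqn:indep}
\D\otimes_{\Z H}I_H\to\D\otimes_{\Z G}I_G
\end{equation}
is injective. Its \textit{$\D$-closure} is the set of $g\in G$ for which $dg$ lies in the image of this map. For $\D=\D_{\Q G}$ these are $L^2$-independence and the $L^2$-closure, cf.~\cite{J:rigid}.

\begin{corollary}\label{cor:subgroups}
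For every subgroup $H\leq G$, the rank of \textup{(\ref{eqn:indep})} and the closure of $H$ are the same for $\D$ and for $\D'$. Moreover, $H$ is $\D$-independent if and only if it is $\D'$-independent.
\end{corollary}
\begin{proof}
The image of (\ref{eqn:indep}) is the span of the $dh$, $h\in H$, so the first statement follows from Theorem \ref{thm:matroid}. The same theorem applies to $H$, with the division rings $\D_H$ and $\D'_H$. It gives a set $T\subseteq H$ which indexes a basis of both $\D_H\otimes_{\Z H}I_H$ and $\D'_H\otimes_{\Z H}I_H$, and these remain bases after extending scalars to $\D$ and $\D'$. So over either division ring, $H$ is independent exactly when $(ds)_{s\in T}$ is linearly independent in the target of (\ref{eqn:indep}). Now apply Theorem \ref{thm:matroid} to $G$.
\end{proof}

\section{Applications to complexes and manifolds}\label{sec:app}
In this last section we give two settings in which all Betti numbers are independent of the field. Let $X$ be a finite connected CW complex with locally indicable fundamental group $G$, and suppose that $\D=\D_{kG}$ exists. For a subcomplex $A$, with preimage $\tilde A$ in the universal cover $\tilde X$, put
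$$
b_n^{(2)}(X,A;k)=\dim_{\D}H_n\big(\D\otimes_{\Z G}C_*(\tilde X,\tilde A)\big).
$$
We omit $A$ when it is empty. For $k=\Q$ these are the $L^2$-Betti numbers, and we omit $k$.

\begin{proposition}\label{prop:pairs}
We have $b_n^{(2)}(X,A;k)=b_n^{(2)}(X,A)$ for $n=0,1$.
\end{proposition}
\begin{proof}
For every $k$, the number in degree zero is $1$ if $A$ is empty and $G$ is trivial, and is $0$ otherwise. Let $E$ be the set of edges of $\tilde X$, oriented equivariantly, and let $F$ be the set of edges of $\tilde A$. As $\tilde X$ is simply connected, its cellular $1$-boundaries are all the cycles of its $1$-skeleton. The cokernel $Q$ of $C_2(\tilde X,\tilde A)\to C_1(\tilde X,\tilde A)$ is therefore $\Z[E]/W$, where $W=\ker\partial+\Z[F]$ is regular.

Apply Theorem \ref{thm:transfer} to the lattices $W+\Z[F']$, where $F'$ runs through the unions of orbits in $E$. It shows that a set of orbit representatives gives a basis of $\D\otimes_{\Z G}Q$ if and only if it gives a basis of $\D_{\Q G}\otimes_{\Z G}Q$. If $v$ is the number of vertices of $X$ outside $A$, then
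$$
b_1^{(2)}(X,A;k)=\dim_{\D}(\D\otimes_{\Z G}Q)-v+b_0^{(2)}(X,A;k),
$$
and each term on the right is unchanged when $k$ is replaced by $\Q$.
\end{proof}

\begin{corollary}
If $X$ has dimension at most two, then $b_n^{(2)}(X;k)=b_n^{(2)}(X)$ for all $n$.
\end{corollary}
\begin{proof}
The alternating sum of the Betti numbers is $\chi(X)$ for every $k$, so this follows from Proposition \ref{prop:pairs}.
\end{proof}

\begin{theorem}\label{thm:manifold}
Let $M$ be a compact connected orientable triangulated $m$-manifold with locally indicable fundamental group $G$, and suppose that $\D_{kG}$ exists. Then $b_n^{(2)}(M;k)=b_n^{(2)}(M)$ for $n\leq1$ and for $n\geq m-1$. If $m\leq4$, the equality holds for all $n$.
\end{theorem}
\begin{proof}
The map $g\mapsto g^{-1}$ makes $\D^{\mathrm{op}}$ a division ring of fractions of $kG$. It is Hughes-free, since in the definition left and right independence of the $t^i$ are equivalent. By Theorem \ref{thm:known}(1), a matrix over $\Z G$ and its conjugate transpose have the same rank over $\D$. Poincar\'e--Lefschetz duality therefore gives
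$$
b_n^{(2)}(M;k)=b_{m-n}^{(2)}(M,\partial M;k),
$$
and the first statement follows from Proposition \ref{prop:pairs}. If $m\leq4$, at most one degree remains, and it is determined by the Euler characteristic.
\end{proof}

Recall that the Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension. For a closed aspherical $4$-manifold as in Theorem \ref{thm:manifold}, it is thus equivalent to the same assertion over $k$.

\begin{remark}
Neither regularity nor the restriction on the degree can be dropped. Let $Y_n$ be the Moore space obtained by attaching an $(n+1)$-cell to $S^n$ by a map of prime degree $p$. The infinite cyclic cover of $S^1\vee Y_n$ is a free $\Z$-CW complex. Its $n$th Betti number is $1$ over $\D_{\F_p\Z}=\F_p(t)$ and $0$ over $\D_{\Q\Z}=\Q(t)$. For $n=1$ this shows that Proposition \ref{prop:pairs} fails for covers other than the universal one, and that Theorem \ref{thm:transfer} fails for lattices which are not regular. For $n\geq2$ the cover is universal, so the proposition fails in every higher degree.
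\end{remark}

\end{document}
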